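\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\erre}{\mathbb{R}}
\newcommand{\sub}{\subseteq}
\newcommand{\iten}{\widehat{\otimes}_\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\def\epsilon{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\numberwithin{equation}{section}

\title[Property (V) in injective tensor products]{Pe{\l}czy\'nski's property (V) in injective tensor products of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pe{\l}czy\'nski asked in 1962 whether $C(K,X)$ has property~(V) whenever the Banach space~$X$ has it. We answer this question in the negative, in ZFC. More precisely, we construct: (i)~an $\mathcal{L}_\infty$ space~$X$ with property~(V) such that $E\iten X$ fails even the reciprocal Dunford-Pettis property for every Banach space~$E$ containing~$\ell_1$; (ii)~an Asplund space~$X$ with property~(V) such that neither $C([0,1],X)$ nor $L_p([0,1],X)$, for $1<p<\infty$, has property~(V). The first example also shows that the Dieudonn\'e property and the reciprocal Dunford-Pettis property do not pass from $X$ to $C([0,1],X)$.
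\end{abstract}

\maketitle

\section{Introduction}

If $K$ is a compact space, then an operator defined on $C(K)$ is either weakly compact or an isomorphism on some copy of~$c_0$. This is a theorem of Pe{\l}czy\'nski~\cite{pel}, and the Banach spaces for which the same alternative holds are said to have property~(V). It strengthens Grothendieck's results~\cite{gro} that $C(K)$ has the Dieudonn\'e property and the reciprocal Dunford-Pettis property. Pe{\l}czy\'nski also proved that $C(K,X)=C(K)\iten X$ has property~(V) when $X$ is reflexive, and he asked whether it is enough to assume that $X$ has property~(V). The same question has been studied for the two properties of Grothendieck.

The main positive answers are gathered below. They are due, respectively, to Cembranos~\cite{cem}, to Cembranos, Kalton, Saab and Saab~\cite{ckss}, to Kalton, Saab and Saab~\cite{kss}, and to Randrianantoanina~\cite{ran}.

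\begin{theo}\label{theo:known}
Let $K$ be a compact space and let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] If $K$ is scattered, then each of the three properties above passes from $X$ to $C(K,X)$.
\item[(ii)] If $X$ has Pe{\l}czy\'nski's property~(u) and contains no copy of~$\ell_1$, then $C(K,X)$ has property~(V).
\item[(iii)] If $X$ contains no copy of~$\ell_1$, then $C(K,X)$ has the Dieudonn\'e property.
\item[(iv)] If $X$ is separable and has property~(V), then so do $C(K,X)$ and $L_p(\mu,X)$, for $1<p<\infty$ and $\mu$ a finite Borel measure on~$K$.
\end{enumerate}
\end{theo}

Talagrand~\cite{tal} showed that the Dunford-Pettis property does not pass from $X$ to $C([0,1],X)$. To our knowledge, the general problem has remained open for each of the three properties in Theorem~\ref{theo:known}(i). We solve all three in the negative.

The approach bears some resemblance to the work of Avil\'es, Mart\'inez-Cervantes, Rodr\'iguez and Rueda Zoca on Corson's property~(C) (see \cite[Theorem~7.5 and Corollary~7.7]{amrr}, which extend a theorem of Plebanek and Sobota~\cite{ple-sob}). They attach to a measure on a dual ball an integral bilinear form, its covariance. A countability property of the injective tensor product then fails because no separable part of the space accounts for that form. For weak compactness, we use measures on the dual ball of~$X$ whose covariances tend to zero, so that a separable part of~$X$ hardly notices a functional chosen at random. The same measures define integral forms on $E\iten X$ in which the first variable records the chosen functional, and these forms are not small. Since a sequence in $E\iten X$ involves only a separable part of~$X$, we obtain a Dunford-Pettis operator which is not weakly compact.

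Some other ingredients have precedents. Our spaces consist of functions with prescribed jumps. That such jumps can prevent the lifting of copies of~$c_0$ is known from the twisted sums with $C[0,1]$ and $C(\omega^\omega)$ of Cabello S\'anchez, Castillo, Kalton and Yost~\cite{ccky}. The use of a random branch of a tree recalls~\cite{tal}, and adding new vectors for each branch recalls~\cite{joh-lin}.

We now describe the contents. Section~\ref{section:pre} contains the definitions and the known facts that we use.

In Section~\ref{section:V} we give a criterion for a twisted sum to have property~(V). With it we construct an $\mathcal{L}_\infty$ space $X_\Sigma$ having property~(V) (Theorem~\ref{theo:V}). Its density character can be taken to be ${\rm non}(\mathcal{M})$, the least cardinality of a non-meager set of reals.

In Section~\ref{section:RDP} we prove that $E\iten X_\Sigma$ fails the reciprocal Dunford-Pettis property whenever $E$ contains~$\ell_1$ (Theorem~\ref{theo:main}). Hence Theorem~\ref{theo:known}(i) characterizes scattered compact spaces, for each of the three properties (Corollary~\ref{cor:CK}). We also show that property~(V) cannot be reduced to separable subspaces (Corollary~\ref{cor:separable}).

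In Section~\ref{section:Asplund} we construct an Asplund space with property~(V) for which this property fails both in $C([0,1],X)$ and in $L_p([0,1],X)$ (Theorem~\ref{theo:Asplund}). Thus, in Theorem~\ref{theo:known}, property~(u) cannot be replaced by property~(V) in~(ii), and separability cannot be dropped from either assertion of~(iv).

Section~\ref{section:Q} lists some remaining questions.

\section{Preliminaries}\label{section:pre}

We work with real Banach spaces. Operators are linear and bounded, subspaces are closed, and $B_X$ is the closed unit ball of~$X$. We put $\N=\{1,2,\dots\}$ and write $(\delta_j)$ for the usual basis of~$c_0$. Note that a subset of $c_0$ whose closure contains all the vectors $\delta_1+\dots+\delta_N$ is not relatively weakly compact.

\subsection{Property (V) and related properties}\label{subsection:V}

A series $\sum x_k$ in~$X$ is {\em weakly unconditionally Cauchy (wuC)} if the sums $\sum_{k\leq N}\theta_kx_k$, for $N\in\N$ and $\theta_k=\pm1$, are uniformly bounded. In this case $(x_k)$ is weakly null. Changing signs and taking sums over disjoint finite sets of indices produces wuC series again.

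An operator $T$ defined on~$X$ is {\em unconditionally converging} if $\|Tx_k\|\to0$ for every wuC series $\sum x_k$. It is {\em weakly completely continuous} if it maps weakly Cauchy sequences to weakly convergent ones, and {\em Dunford-Pettis} if it maps weakly null sequences to norm null ones. The space $X$ has {\em property~(V)}, the {\em Dieudonn\'e property} or the {\em reciprocal Dunford-Pettis property} if every operator on~$X$ of the first, second or third kind, respectively, is weakly compact. Each of these properties implies the next.

A bounded set $H\sub X^*$ is a {\em V-set} if $\sup_{x^*\in H}|x^*(x_k)|\to0$ for every wuC series $\sum x_k$ in~$X$. Relatively norm compact sets are V-sets, and so are convex hulls and differences of V-sets. By~\cite{pel}, $X$ has property~(V) if and only if every V-set in~$X^*$ is relatively weakly compact. A closed unital subalgebra of $C(L)$, or of $\ell_\infty(P)$, is isometric to the space of continuous functions on its spectrum, so it has property~(V).

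We need the following criterion (see \cite{ulg} and \cite{drs}).

\begin{lem}\label{lem:convex}
A bounded subset $H$ of a Banach space is relatively weakly compact if and only if, for every sequence $(x_n)$ in~$H$, there is a weakly convergent sequence $(v_n)$ with $v_n\in{\rm co}\{x_j:j\geq n\}$ for all~$n$.
\end{lem}

\subsection{The injective tensor product}\label{subsection:iten}

For $u=\sum_i e_i\otimes x_i\in E\otimes X$ and $e^*\in E^*$, put $F_u(e^*):=\sum_i e^*(e_i)x_i$. The injective norm is $\|u\|=\sup\{\|F_u(e^*)\|:e^*\in B_{E^*}\}$, and $E\iten X$ is the corresponding completion (see~\cite{rya}). For each~$e^*$, the map $u\mapsto F_u(e^*)$ extends to an operator from $E\iten X$ to~$X$ of norm at most $\|e^*\|$. For each $u\in E\iten X$, the map $F_u$ is $w^*$-to-norm continuous on bounded sets and has separable range.

We have $C(K)\iten X=C(K,X)$. If $K$ is not scattered, then $C(K)$ contains~$\ell_1$ and $K$ carries an atomless regular Borel probability measure (see~\cite{pel-sem}).

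\subsection{The James tree space}\label{subsection:JT}

Let $\T$ be the tree of finite sequences of zeros and ones, ordered by extension~$\preceq$, and let $|t|$ be the length of $t\in\T$. For a {\em branch} $b\in\{0,1\}^\N$ and $n\geq0$, the node $b|n$ is the restriction of~$b$ to its first $n$ entries. We write $t\prec b$ if $t=b|n$ for some~$n$. A {\em segment} is a set of the form $\{t:s\preceq t\preceq s'\}$. The space $JT$ of~\cite{jam} consists of all $a:\T\to\erre$ for which
$$
 \|a\|_{JT}:=\sup\Big(\sum_i\Big(\sum_{t\in S_i}a(t)\Big)^2\Big)^{1/2}<\infty,
$$
where the supremum runs over all finite families $(S_i)$ of pairwise disjoint segments. The unit vectors, ordered by levels, form a basis of~$JT$. The dual $JT^*$ is the closed span of the coordinate functionals and the branch functionals $a\mapsto\sum_n a(b|n)$ (see~\cite{lin-ste}).

\section{Property (V) and twisted sums}\label{section:V}

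Both of our examples have a $C(K)$ subspace with separable quotient. The following criterion reduces the verification of property~(V) to a lifting problem.

\begin{pro}\label{pro:three}
Let $q:X\to Y$ be a surjective operator whose kernel has property~(V). Suppose that a bounded set $H\sub Y^*$ is relatively weakly compact whenever $q^*(H)$ is a V-set. Then $X$ has property~(V).
\end{pro}
\begin{proof}
Write $Z:=\ker q$ and let $(x_n^*)$ be a sequence in a V-set of~$X^*$. The restrictions $x_n^*|_Z$ form a V-set in~$Z^*$, so they have a weakly convergent subsequence. By Mazur's theorem, there are $v_n^*\in{\rm co}\{x_j^*:j\geq n\}$ such that $(v_n^*|_Z)$ is norm convergent. The Hahn-Banach theorem provides a norm convergent sequence $(r_n^*)$ in~$X^*$ with $r_n^*|_Z=v_n^*|_Z$: extend the limit, and extend each difference from the limit with the same norm.

Since $q$ is onto, $v_n^*-r_n^*=q^*(a_n)$ for a bounded sequence $(a_n)$ in~$Y^*$. The set $\{q^*(a_n):n\in\N\}$ is contained in a difference of two V-sets. Hence $(a_n)$ has a weakly convergent subsequence, and then so does $(v_n^*)$. Lemma~\ref{lem:convex} shows that every V-set in~$X^*$ is relatively weakly compact.
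\end{proof}

We now fix the notation for the first example. Split $\N$ into consecutive intervals $I_1,I_2,\dots$ with $|I_n|=8^n$, and write $I_{\leq N}:=I_1\cup\dots\cup I_N$. For $y,y'\in\ell_\infty$, put
$$
 \langle y,y'\rangle_n:=8^{-n}\sum_{j\in I_n}y(j)y'(j).
$$
Let $W:=\{-1,1\}^\N$ and let $\tau_n:W\to W$ change the sign of all the coordinates in~$I_n$. Fix a dense non-meager set $\Sigma\sub W$. One can take $\Sigma=W$, or choose $\Sigma$ of cardinality ${\rm non}(\mathcal{M})$. Consider the compact spaces
$$
 \Delta:=(\N\cup\{\infty\})^\Sigma \quad\text{and}\quad L:=W\times\Delta,
$$
where $\N\cup\{\infty\}$ is the one-point compactification of~$\N$, and the closed sets
$$
 D_n:=\big\{(w,z)\in L:\ z_\sigma=n \text{ for every $\sigma\in\Sigma$ with } |\langle w,\sigma\rangle_n|>2^{-n}\big\}.
$$

\begin{defi}\label{defi:X}
We denote by $X_\Sigma$ the subspace of $C(L)\oplus_\infty c_0$ consisting of all pairs $(f,y)$ such that
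\begin{equation}\label{eqn:jump}
 \frac{f(w,z)-f(\tau_nw,z)}{2}=\langle w,y\rangle_n
 \quad\text{for all $n\in\N$ and $(w,z)\in D_n$.}
\end{equation}
The operator $q:X_\Sigma\to c_0$ is given by $q(f,y):=y$.
\end{defi}

\begin{lem}\label{lem:lift}
The following statements hold:
\begin{enumerate}
\item[(i)] For each $N\in\N$ there is a linear isometry $s_N$, from the space of vectors of $c_0$ supported in $I_{\leq N}$ into $X_\Sigma$, such that $q(s_Ny)=y$. In particular, $q$ is onto.
\item[(ii)] For each $\sigma\in\Sigma$ there is a wuC series $\sum_n\xi_{\sigma,n}$ in $X_\Sigma$ such that $q(\xi_{\sigma,n})=\sigma\chi_{I_n}$ for all~$n$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The projections of the sets $D_n$ to~$\Delta$ are pairwise disjoint. Indeed, suppose that $(w,z)\in D_n$ and $(w',z)\in D_m$ with $n\neq m$. By density, some $\sigma\in\Sigma$ agrees with $w$ on~$I_n$ and with $w'$ on~$I_m$. Then $z_\sigma=n$ and $z_\sigma=m$, which is absurd.

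Choose pairwise disjoint clopen sets $U_1,\dots,U_N\sub\Delta$ containing the projections of $D_1,\dots,D_N$, respectively. For $y$ supported in $I_{\leq N}$, define $s_Ny:=(f,y)$, where
$$
 f(w,z):=\sum_{n\leq N}\chi_{U_n}(z)\langle w,y\rangle_n.
$$
Then $\|f\|\leq\|y\|$. If $n\leq N$ and $z\in U_n$, then $f(w,z)=\langle w,y\rangle_n=-f(\tau_nw,z)$. If $n>N$, both sides of~\eqref{eqn:jump} vanish. Thus $s_Ny\in X_\Sigma$. A dense set of vectors of~$c_0$ have preimages of the same norm, so $q$ is onto.

(ii) Define $u_{\sigma,n}\in C(L)$ by
$$
 u_{\sigma,n}(w,z):=
 \begin{cases}
 \langle w,\sigma\rangle_n & \text{if $z_\sigma=n$ or $|\langle w,\sigma\rangle_n|\leq 2^{-n}$,}\\
 0 & \text{otherwise.}
 \end{cases}
$$
This function changes sign under~$\tau_n$, is invariant under $\tau_m$ for $m\neq n$, and equals $\langle w,\sigma\rangle_n$ on~$D_n$. Therefore $\xi_{\sigma,n}:=(u_{\sigma,n},\sigma\chi_{I_n})$ belongs to~$X_\Sigma$. At each point of~$L$, the equality $z_\sigma=n$ holds for at most one~$n$. Hence $\sum_n|u_{\sigma,n}|\leq1+\sum_n2^{-n}=2$, and the series is wuC.
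\end{proof}

\begin{theo}\label{theo:V}
The space $X_\Sigma$ is an $\mathcal{L}_\infty$ space with property~(V). It contains $\ell_1$ and has density character~$|\Sigma|$.
\end{theo}
\begin{proof}
The kernel $Z$ of~$q$ is identified with the set of all $f\in C(L)$ such that $f(w,z)=f(\tau_nw,z)$ whenever $n\in\N$ and $(w,z)\in D_n$. This is a closed unital subalgebra of $C(L)$. So $Z$ has property~(V) and $Z^{**}$ is injective. It follows that $X_\Sigma^{**}$ is isomorphic to the injective space $Z^{**}\oplus\ell_\infty$, hence $X_\Sigma$ is an $\mathcal{L}_\infty$ space (see~\cite{lin-ros}). The functions depending only on~$z$ form a copy of $C(\Delta)$ in~$Z$. This gives the last assertion, since $\Delta$ is not scattered and both $\Delta$ and~$L$ have weight~$|\Sigma|$.

To apply Proposition~\ref{pro:three}, let $H\sub\ell_1$ be bounded and not relatively weakly compact. The tails of its elements are not uniformly small. So there are $\epsilon>0$, elements $a_k\in H$ and successive finite intervals $A_1<A_2<\dots$ of~$\N$ such that
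$$
 \sum_{j\in M_k}|a_k(j)|>\epsilon, \quad\text{where } M_k:=\bigcup_{n\in A_k}I_n.
$$
For $\sigma\in W$, let $R(\sigma)$ be the set of all $k$ such that $\sigma(j)a_k(j)=|a_k(j)|$ for every $j\in M_k$. The set of all $\sigma$ for which $R(\sigma)$ is infinite is a dense $G_\delta$ in~$W$, so it contains some $\sigma\in\Sigma$. The vectors $x_k:=\sum_{n\in A_k}\xi_{\sigma,n}$ form a wuC series, and $q^*(a_k)(x_k)>\epsilon$ for all $k\in R(\sigma)$. Thus $q^*(H)$ is not a V-set.
\end{proof}

\section{The reciprocal Dunford-Pettis property and injective tensor products}\label{section:RDP}

This section is devoted to our main result.

\begin{theo}\label{theo:main}
Let $E$ be a Banach space containing a copy of~$\ell_1$. Then there is a Dunford-Pettis operator from $E\iten X_\Sigma$ to $c_0$ which is not weakly compact.
\end{theo}

The operator will be an average of the operators
$$
 Q_\omega:X_\Sigma\to c_0,\quad Q_\omega(f,y):=\big(\langle\omega,y\rangle_n\big)_{n\in\N},\qquad \omega\in W.
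$$
They have norm at most~$1$. The map $(\omega,x)\mapsto Q_\omega x$ is jointly continuous, because finitely supported vectors are dense in~$c_0$. Moreover,
\begin{equation}\label{eqn:diagonal}
 Q_\omega\big(s_N(\omega\chi_{I_{\leq N}})\big)=\delta_1+\dots+\delta_N
 \quad\text{for all $\omega\in W$ and $N\in\N$.}
\end{equation}
Let $\lambda$ be the usual product probability on~$W$. The first of our two lemmata is the covariance estimate mentioned in the introduction.

\begin{lem}\label{lem:covariance}
Let $\Sigma_0\sub W$ be countable. Then $\lambda$-almost every $\omega\in W$ has the following property: for each $\sigma\in\Sigma_0$ we have $|\langle\omega,\sigma\rangle_n|\leq2^{-n}$ for all large enough~$n$.
\end{lem}
\begin{proof}
The covariance of the random functional $\langle\omega,\cdot\rangle_n$ is
$$
 \int_W\langle\omega,y\rangle_n\langle\omega,y'\rangle_n\,d\lambda(\omega)=8^{-n}\langle y,y'\rangle_n.
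$$
Taking $y=y'=\sigma$, Chebyshev's inequality gives $\lambda(\{\omega:|\langle\omega,\sigma\rangle_n|>2^{-n}\})\leq2^{-n}$. Now apply the Borel-Cantelli lemma to each $\sigma\in\Sigma_0$.
\end{proof}

\begin{lem}\label{lem:separable}
Let $X_0$ be a separable subspace of~$X_\Sigma$. Then $Q_\omega|_{X_0}$ is Dunford-Pettis for $\lambda$-almost every $\omega\in W$.
\end{lem}
\begin{proof}
A continuous function on~$L$ depends on countably many coordinates. So there is a countable set $\Sigma_0\sub\Sigma$ such that, for every $(f,y)\in X_0$, the value $f(w,z)$ depends only on $w$ and $z|_{\Sigma_0}$. Fix $\omega$ as in Lemma~\ref{lem:covariance}.

Suppose that $Q_\omega|_{X_0}$ is not Dunford-Pettis. Then there are $\epsilon>0$, a weakly null sequence $((f_k,y_k))_k$ in~$X_0$ and $n_k\in\N$ such that $|\langle\omega,y_k\rangle_{n_k}|>\epsilon$ for all~$k$. Since $(y_k)$ tends to zero coordinatewise, $n_k\to\infty$.

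By a {\em box} we mean a set of the form
$$
 V=\{(w,z)\in L:\ w|_{I_{\leq m}}=v \text{ and } z_\sigma\in U_\sigma \text{ for all }\sigma\in\Phi\},
$$
where $m\geq0$, $v\in\{-1,1\}^{I_{\leq m}}$, the set $\Phi\sub\Sigma_0$ is finite, and each $U_\sigma$ is a non-empty clopen subset of $\N\cup\{\infty\}$.

{\em Claim: given a box $V$, for all large enough $k$ there is a box $V'\sub V$ on which $|f_k|>\epsilon$.} Let $k$ be so large that $n:=n_k$ satisfies $n>m$ and $|\langle\omega,\sigma\rangle_n|\leq2^{-n}$ for all $\sigma\in\Phi$. Let $w\in W$ agree with $v$ on $I_{\leq m}$ and with $\omega$ elsewhere. Choose $z\in\Delta$ with $z_\sigma\in U_\sigma$ for $\sigma\in\Phi$ and $z_\sigma=n$ for $\sigma\notin\Phi$. Both $(w,z)$ and $(\tau_nw,z)$ lie in~$V$. Also $(w,z)\in D_n$, because no $\sigma$ with $|\langle w,\sigma\rangle_n|>2^{-n}$ belongs to~$\Phi$. By~\eqref{eqn:jump},
$$
 |f_k(w,z)-f_k(\tau_nw,z)|=2|\langle\omega,y_k\rangle_n|>2\epsilon.
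$$
Hence $|f_k|>\epsilon$ at one of these two points, and so on a basic clopen neighborhood of it contained in~$V$. Neither $f_k$ nor $V$ depends on the coordinates in $\Sigma\setminus\Sigma_0$, so the restrictions on these coordinates can be discarded. This proves the claim.

Starting from~$L$, the claim yields boxes $V_1\supseteq V_2\supseteq\dots$ and indices $k_1<k_2<\dots$ with $|f_{k_i}|>\epsilon$ on~$V_i$. By compactness, the boxes have a common point. The sequence $(f_k)$ does not tend to zero at that point, although it is weakly null. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Choose $(e_j)$ in $B_E$ and $c>0$ such that $\|\sum_ja_je_j\|\geq c\sum_j|a_j|$ for all finitely supported scalar sequences $(a_j)$. The set
$$
 K:=\{e^*\in c^{-1}B_{E^*}:\ e^*(e_j)\in\{-1,1\}\text{ for all }j\in\N\}
$$
is $w^*$-compact. The map $\rho:K\to W$ given by $\rho(e^*):=(e^*(e_j))_j$ is continuous, and it is onto by the Hahn-Banach theorem. So there is a regular Borel probability measure $\nu$ on~$K$ whose image under $\rho$ is~$\lambda$. With the notation of Subsection~\ref{subsection:iten}, define
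$$
 T:E\iten X_\Sigma\to c_0,\quad Tu:=\int_KQ_{\rho(e^*)}\big(F_u(e^*)\big)\,d\nu(e^*).
$$
The integrand is continuous and bounded in norm by $c^{-1}\|u\|$, so $T$ is an operator.

{\em Step 1: $T$ is Dunford-Pettis.} Let $(u_k)$ be weakly null in $E\iten X_\Sigma$. The ranges of all the maps $F_{u_k}$ are contained in a separable subspace $X_0\sub X_\Sigma$, and $(F_{u_k}(e^*))_k$ is weakly null for every $e^*\in K$. By Lemma~\ref{lem:separable}, we have $\|Q_{\rho(e^*)}(F_{u_k}(e^*))\|\to0$ for $\nu$-almost every~$e^*$. The dominated convergence theorem gives $\|Tu_k\|\to0$.

{\em Step 2: $T$ is not weakly compact.} For $N\in\N$, put $u_N:=\sum_{j\in I_{\leq N}}e_j\otimes s_N(\delta_j)$. For every $e^*\in E^*$ we have
$$
 F_{u_N}(e^*)=s_N\Big(\sum_{j\in I_{\leq N}}e^*(e_j)\delta_j\Big),
$$
so $\|u_N\|\leq1$. If $e^*\in K$, then $F_{u_N}(e^*)=s_N(\rho(e^*)\chi_{I_{\leq N}})$. By~\eqref{eqn:diagonal}, $Tu_N=\delta_1+\dots+\delta_N$.
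\end{proof}

In particular, $X_\Sigma\iten X_\Sigma$ fails the reciprocal Dunford-Pettis property. For spaces of continuous functions we obtain the announced answer to Pe{\l}czy\'nski's question and to its two variants.

\begin{cor}\label{cor:CK}
Let $K$ be a compact space. The following statements are equivalent:
\begin{enumerate}
\item[(i)] $K$ is scattered.
\item[(ii)] $C(K,X_\Sigma)$ has property~(V).
\item[(iii)] $C(K,X_\Sigma)$ has the Dieudonn\'e property.
\item[(iv)] $C(K,X_\Sigma)$ has the reciprocal Dunford-Pettis property.
\end{enumerate}
\end{cor}
\begin{proof}
Theorems~\ref{theo:known}(i) and~\ref{theo:V} give (i)$\Rightarrow$(ii). The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) hold in every Banach space. For (iv)$\Rightarrow$(i), apply Theorem~\ref{theo:main} to $E=C(K)$.
\end{proof}

The next result explains why Theorem~\ref{theo:known}(iv) cannot be extended by a separable reduction.

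\begin{cor}\label{cor:separable}
There is a separable subspace of $X_\Sigma$ which is not contained in any separable subspace of $X_\Sigma$ having the reciprocal Dunford-Pettis property.
\end{cor}
\begin{proof}
Take the closed span of the ranges of the maps~$s_N$. If a separable subspace $X_0$ contains it, then $Q_\omega|_{X_0}$ is never weakly compact, by~\eqref{eqn:diagonal}. By Lemma~\ref{lem:separable}, it is Dunford-Pettis for some~$\omega$.
\end{proof}

\section{Asplund spaces and property (V) in spaces of vector-valued functions}\label{section:Asplund}

In view of Theorem~\ref{theo:known}(iii), a space with the properties of $X_\Sigma$ must contain~$\ell_1$. For property~(V) alone, there is a much smaller counterexample. Recall that a Banach space is {\em Asplund} if all its separable subspaces have separable dual.

\begin{theo}\label{theo:Asplund}
There is an Asplund space $X_\T$ with property~(V) such that:
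\begin{enumerate}
\item[(i)] $C(K,X_\T)$ fails property~(V) for every non-scattered compact space~$K$.
\item[(ii)] $L_p(\mu,X_\T)$ fails property~(V) for every $1<p<\infty$ and every finite measure~$\mu$ which is not purely atomic.
\end{enumerate}
\end{theo}

We first replace the quotient $c_0$ by a space in which only the branches of~$\T$ have to be lifted. Let $G$ be the space of all $a:\T\to\erre$ with $|a|\in JT$, normed by $\|a\|_G:=\|\,|a|\,\|_{JT}$. The norm of $JT$ is monotone on non-negative functions, so $G$ is a Banach lattice. Its unit vectors form a boundedly complete $1$-unconditional basis. Thus $G=Y^*$, where $Y$ is the closed span of the coordinate functionals $(e_t)_{t\in\T}$. We regard the elements of~$Y$ as functions on~$\T$. From the definition of the norm we get
\begin{equation}\label{eqn:Y}
 \|y\|_\infty\leq\|y\|_Y \quad\text{and}\quad \Big\|\sum_{n\leq N}\theta_ne_{b|n}\Big\|_Y\leq1
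\end{equation}
for all $y\in Y$, all branches~$b$, all $N$ and all scalars $|\theta_n|\leq1$.

\begin{lem}\label{lem:G}
Let $H\sub G$ be a bounded set such that
\begin{equation}\label{eqn:tails}
 \lim_{N\to\infty}\,\sup_{a\in H}\sum_{n\geq N}|a(b|n)|=0\quad\text{for every branch $b$.}
\end{equation}
Then $H$ is relatively weakly compact.
\end{lem}
\begin{proof}
Let $(a_k)$ be a sequence in~$H$. Passing to a subsequence, we may assume that it converges pointwise to some $a\in G$. By~\eqref{eqn:tails}, we have $\sum_n|a_k(b|n)-a(b|n)|\to0$ for every branch~$b$. The description of $JT^*$ in Subsection~\ref{subsection:JT} shows that $(|a_k-a|)_k$ is weakly null in~$JT$. So there are convex combinations of its tails which tend to zero in the norm of~$JT$. The same convex combinations of the $a_k$ converge to~$a$ in~$G$, and Lemma~\ref{lem:convex} applies.
\end{proof}

Let $P$ be the set of all finite sequences
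$$
 p=\big((t_1,\theta_1),\dots,(t_r,\theta_r)\big),
 \quad t_1\prec\dots\prec t_r \text{ in }\T,\quad\theta_i=\pm1,\quad 1\leq r\leq|t_1|+1.
$$
Write $t(p):=t_r$ and $\theta(p):=\theta_r$, and let $p'$ be obtained from~$p$ by changing the last sign. For $t\in\T$, define $h_t\in\ell_\infty(P)$ by $h_t(p):=\theta_i$ if $t=t_i$, and $h_t(p):=0$ if $t$ does not occur in~$p$. For a branch $b$ and $t\prec b$, define
$$
 u_{b,t}(p):=
 \begin{cases}
 0 & \text{if $t=t_i$ and $t_{i+1}\prec b$ for some $i<r$,}\\
 h_t(p) & \text{otherwise.}
 \end{cases}
$$
Thus $u_{b,t}(p)\neq0$ exactly when $t$ is the last node of~$p$ lying on~$b$. Given a set $B$ of branches, let $\A_B$ be the closed unital subalgebra of $\ell_\infty(P)$ generated by all the functions $h_t$ and all the functions $u_{b,t}$ with $b\in B$. We write $\A$ when $B$ is the set of all branches. Every separable subspace of~$\A$ is contained in $\A_B$ for some countable~$B$.

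\begin{defi}
We denote by $X_\T$ the subspace of $\A\oplus_\infty Y$ consisting of all pairs $(f,y)$ such that
\begin{equation}\label{eqn:jump2}
 \frac{f(p)-f(p')}{2}=\theta(p)\,y(t(p))\quad\text{for all }p\in P.
\end{equation}
\end{defi}

For the rest of the section, $q:X_\T\to Y$ is the operator $q(f,y):=y$. If $y$ is supported on the nodes of length at most~$N$, we put
$$
 s_Ny:=\Big(\sum_{|t|\leq N}y(t)\,h_t\prod_{t\prec s,\ |s|\leq N}(1-h_s^2),\ y\Big).
$$
At a point $p\in P$, only the last node of~$p$ of length at most~$N$ can contribute to this sum. Hence \eqref{eqn:jump2} holds, and $\|s_Ny\|=\|y\|$ by~\eqref{eqn:Y}. In particular, $q$ is onto.

\begin{lem}\label{lem:AsplundV}
The space $X_\T$ is Asplund and has property~(V).
\end{lem}
\begin{proof}
{\em Step 1: $X_\T$ is Asplund.} Since $Y^*$ is separable, it suffices to show that $\A_B$ has countable spectrum whenever $B$ is countable. This spectrum is metrizable and the evaluations at points of~$P$ are dense in it. So each character $\phi$ is the limit of the evaluations at some sequence $(p_k)$. We pass to subsequences without further comment.

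If the length of the first node of $p_k$ tends to infinity, then $\phi$ vanishes on all the generators. Otherwise we may assume that the first node is constant, so the sequences $p_k$ have bounded length. Then either $(p_k)$ is constant, or each $p_k$ begins with a fixed $p\in P$ followed by a node $v_k$ with $|v_k|\to\infty$. In the last case, $\phi$ agrees with the evaluation at~$p$ on every generator, except that $\phi(u_{b,t(p)})=0$ if $b\in B$ satisfies $v_k\prec b$ for all large~$k$. There is at most one such~$b$. Altogether, there are only countably many possibilities for~$\phi$.

{\em Step 2: $X_\T$ has property~(V).} The kernel of~$q$ is identified with the closed unital subalgebra $\{f\in\A:f(p)=f(p')\text{ for all }p\in P\}$, so it has property~(V).

Fix a branch~$b$. For $t\prec b$, the pair $\xi_{b,t}:=(u_{b,t},e_t)$ satisfies~\eqref{eqn:jump2}: if $t(p)=t$, then $u_{b,t}(p)=\theta(p)=-u_{b,t}(p')$, and otherwise $u_{b,t}(p)=u_{b,t}(p')$. The functions $u_{b,t}$, for $t\prec b$, have disjoint supports. Together with~\eqref{eqn:Y}, this shows that $\sum_n\xi_{b,b|n}$ is wuC.

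Let $H\sub Y^*$ be bounded and suppose that \eqref{eqn:tails} fails for~$b$. Then there are $\epsilon>0$, elements $a_k\in H$ and successive finite intervals $A_k$ with $\sum_{n\in A_k}|a_k(b|n)|>\epsilon$. The vectors
$$
 x_k:=\sum_{n\in A_k}{\rm sign}(a_k(b|n))\,\xi_{b,b|n}
$$
form a wuC series with $q^*(a_k)(x_k)>\epsilon$, so $q^*(H)$ is not a V-set. Lemma~\ref{lem:G} and Proposition~\ref{pro:three} complete the proof.
\end{proof}

For each branch~$b$, define $Q_b:X_\T\to c_0$ by $Q_b(f,y):=(y(b|n))_{n\in\N}$. As before, $\|Q_b\|\leq1$ and $(b,x)\mapsto Q_bx$ is jointly continuous. A sequence $(x_k)$ is {\em weakly $2$-summable} if there is $C$ such that $\sum_k|x^*(x_k)|^2\leq C^2\|x^*\|^2$ for every functional~$x^*$. The following is the counterpart of Lemma~\ref{lem:separable}.

\begin{lem}\label{lem:separable2}
Let $X_0$ be a separable subspace of $X_\T$. Then, for all but countably many branches~$b$, the operator $Q_b$ maps every weakly $2$-summable sequence in~$X_0$ to a norm null sequence.
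\end{lem}
\begin{proof}
Choose a countable set $B$ with $X_0\sub\A_B\oplus Y$, and fix $b\notin B$. Suppose that $p=((t_1,\theta_1),\dots,(t_r,\theta_r))\in P$ has all its nodes on~$b$ and that $r\leq|t_1|$. Then
\begin{equation}\label{eqn:limit}
 \lim_{n\to\infty}f\big(p^\frown(b|n,\theta)\big)=f(p)
 \quad\text{for all $f\in\A_B$ and $\theta=\pm1$.}
\end{equation}
Indeed, this holds for the generators, since $b|n$ eventually leaves each branch in~$B$. The functions satisfying~\eqref{eqn:limit} form a closed unital algebra.

Suppose that the conclusion fails for~$b$. Then there are $\epsilon>0$, a weakly $2$-summable sequence $((f_k,y_k))_k$ in~$X_0$, with constant~$C$, and $n_k\in\N$ such that $|y_k(b|n_k)|>\epsilon$ for all~$k$. The sequence is weakly null, so $n_k\to\infty$. Fix an integer $R>C^2/\epsilon^2$.

Choose $k_1$ with $n_{k_1}\geq R$. By~\eqref{eqn:jump2}, one of the two points $p_1=((b|n_{k_1},\pm1))$ satisfies $|f_{k_1}(p_1)|>\epsilon$. Suppose that $r<R$ and that we have found $k_1<\dots<k_r$ and $p_r\in P$, with nodes $b|n_{k_1},\dots,b|n_{k_r}$, such that $|f_{k_i}(p_r)|>\epsilon$ for all $i\leq r$. By~\eqref{eqn:limit}, if $k_{r+1}>k_r$ is large enough, these $r$ inequalities also hold at both points $p_r{}^\frown(b|n_{k_{r+1}},\pm1)$. By~\eqref{eqn:jump2}, we have $|f_{k_{r+1}}|>\epsilon$ at one of them, which we call $p_{r+1}$. After $R$ steps we get
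$$
 \sum_k|f_k(p_R)|^2\geq R\epsilon^2>C^2.
$$
This is a contradiction, since evaluation at $p_R$ has norm at most~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:Asplund}]
Let $(\Omega,\nu)$ be an atomless probability space. Choose a measurable map $\rho:\Omega\to\{0,1\}^\N$ whose distribution is the usual product probability, and define the operator
$$
 T:L_1(\nu,X_\T)\to c_0,\quad TF:=\int_\Omega Q_{\rho(\omega)}\big(F(\omega)\big)\,d\nu(\omega).
$$

{\em Step 1: $T$ is unconditionally converging.} Let $\sum F_k$ be wuC in $L_1(\nu,X_\T)$. We may assume that all the functions $F_k$ take values in a separable subspace~$X_0$. Put
$$
 g_N(\omega):=2^{-N}\sum_{\theta\in\{-1,1\}^N}\Big\|\sum_{k\leq N}\theta_kF_k(\omega)\Big\|.
$$
By convexity, $(g_N)$ is increasing and $\|F_k(\omega)\|\leq g_k(\omega)$. The integrals of the $g_N$ are bounded, so $g:=\sup_Ng_N$ is integrable. Whenever $g(\omega)<\infty$, Khintchine's inequality shows that $(F_k(\omega))_k$ is weakly $2$-summable. Countable sets of branches have measure zero, so Lemma~\ref{lem:separable2} gives $\|Q_{\rho(\omega)}(F_k(\omega))\|\to0$ almost everywhere. By dominated convergence, $\|TF_k\|\to0$.

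{\em Step 2.} For $N\in\N$, the function
$$
 \Psi_N(\omega):=s_N\Big(\sum_{n=1}^Ne_{\rho(\omega)|n}\Big)
$$
is simple, takes values in $B_{X_\T}$ and satisfies $T\Psi_N=\delta_1+\dots+\delta_N$.

To prove~(ii), let $\nu$ be the normalized restriction of~$\mu$ to its atomless part. Compose $T$ with the restriction operator from $L_p(\mu,X_\T)$ to $L_1(\nu,X_\T)$. The result is unconditionally converging by Step~1. It is not weakly compact, because the functions $\Psi_N$, extended by zero, are bounded in $L_p(\mu,X_\T)$.

To prove~(i), let $\nu$ be an atomless regular Borel probability measure on~$K$. Compose $T$ with the natural operator from $C(K,X_\T)$ to $L_1(\nu,X_\T)$. Again the result is unconditionally converging. By the regularity of~$\nu$ and Urysohn's lemma, each $\Psi_N$ is a limit in $L_1(\nu,X_\T)$ of elements of $B_{C(K,X_\T)}$. So the closure of the image of this ball contains all the vectors $\delta_1+\dots+\delta_N$, and the composition is not weakly compact.

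The remaining assertions are Lemma~\ref{lem:AsplundV}.
\end{proof}

\section{Questions}\label{section:Q}

The examples above leave the following points undecided.

\begin{enumerate}
\item[(a)] If ${\rm non}(\mathcal{M})=\omega_1$, then Pe{\l}czy\'nski's question has a negative answer for a space of density character~$\omega_1$. Is it consistent that $C(K,X)$ has property~(V) for every compact space~$K$ and every space $X$ of density character~$\omega_1$ with property~(V)?
\item[(b)] Suppose that $X$ has property~(V) and is a Banach lattice, or a Grothendieck space. Does $C([0,1],X)$ have property~(V)?
\item[(c)] Does the converse of Theorem~\ref{theo:main} hold? That is, does $E\iten X_\Sigma$ have the reciprocal Dunford-Pettis property whenever $E$ contains no copy of~$\ell_1$?
\end{enumerate}

\end{document}
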